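\documentclass[a4paper,10pt,reqno]{amsart}

\usepackage[english]{babel}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsfonts,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}
\setlist[enumerate]{topsep=0.2em, itemsep=0.2em, leftmargin=2em}

\newcommand{\df}{\mathrm{d}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\TT}{\mathcal{T}}
\DeclareMathOperator{\diver}{div}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Ch}{Ch}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[A dichotomy for embedded stable surfaces]{A dichotomy for embedded stable surfaces in manifolds with a Killing vector field}
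\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a complete embedded stable surface of constant mean curvature in a closed three-manifold is either everywhere tangent or everywhere transverse to each Killing vector field. Nothing is assumed about its topology, area growth or conformal type, and the result holds in all dimensions for hypersurfaces with bounded second fundamental form. We give two applications. First, no homogeneous three-sphere contains such a surface, which is the embedded case of a conjecture of Meeks, P\'erez and Ros. Hence every complete embedded minimal surface of finite topology in a homogeneous three-sphere is compact. Second, above the critical mean curvature, complete embedded surfaces with bounded curvature are compact in the closed quotients of $\mathbb{E}(\kappa,\tau)$ with $\kappa\leq0$, and proper in $\mathrm{Nil}_3$ and $\widetilde{\mathrm{E}}(2)$.
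\end{abstract}

\maketitle

\section{Introduction}

The normal component of a Killing vector field is a Jacobi function on any surface with constant mean curvature $H$ (an $H$-surface). If this function has no zeros, then the surface is locally a Killing graph and it is stable. A basic question goes in the opposite direction: must a complete stable $H$-surface be either transverse or tangent to the field? The answer is yes for compact surfaces, which were classified in Killing submersions by Lerma and Manzano~\cite{LerMan}. It is also yes if the surface is parabolic and the field is bounded, by work of Manzano, P\'erez and Rodr\'iguez~\cite{MaPR}. However, the stable surfaces that arise as limits of other surfaces come with no information about their size at infinity.

Our starting point is the last section of the work of Del Prete, Lee and Manzano~\cite{DLM}. They showed that a Killing submersion $\mathbb{E}(M,\tau,\mu)$ has no entire $H$-graph once $2|H|$ exceeds a weighted Cheeger constant $\Ch(M,\mu)$. In rotational warped products, they found that graphs are replaced above this value by spheres, or by \emph{cigars} asymptotic to a vertical cylinder. They also suggested that $\frac12\Ch(M,\mu)$ is related to the critical mean curvature of homogeneous three-manifolds, which governs the existence of $H$-spheres~\cite{MMPR}.

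Two conjectures predict a much stronger rigidity beyond the critical value, see~\cite{MPR08,MP12}. The first one says that there are no complete stable $H$-surfaces in a homogeneous three-sphere for any $H$, nor in $\mathbb{E}(\kappa,\tau)$ if $\kappa\leq0$ and $4H^2+\kappa>0$. The second one is a Calabi--Yau conjecture, modeled on the theorem of Colding and Minicozzi in $\mathbb{R}^3$~\cite{CM}. It says that, in the same range, complete embedded $H$-surfaces with positive injectivity radius are proper.

To our knowledge, the results available on these conjectures assume parabolicity or recurrence, or else they use the Gauss--Bonnet formula and need a lower bound on the ambient scalar curvature in terms of $H$, see~\cite{Rosenberg,MPR08,MaPR}. For instance, Meeks and P\'erez~\cite{MP17} proved that complete embedded minimal surfaces of finite topology are compact in those homogeneous three-spheres whose scalar curvature is non-negative. This leaves out an open set of left-invariant metrics on $\mathrm{SU}(2)$, including Berger spheres. We also mention that \emph{closed} weakly stable surfaces in $\mathrm{Nil}_3$ have recently been classified by Espinar and Mira~\cite{EM}.

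In this paper we replace all these assumptions by embeddedness. Our main result (Theorem~\ref{thm:dichotomy}) states that, in any closed three-manifold, a complete embedded stable $H$-surface is either everywhere tangent or everywhere transverse to each Killing field. The surface need not be proper, and it may be dense. The theorem holds in every dimension if the second fundamental form is bounded, and Example~\ref{ex:sharp} shows that it fails for immersed surfaces.

As a first application, we prove that no homogeneous three-sphere contains a complete embedded stable $H$-surface. We deduce the Calabi--Yau conjecture for minimal surfaces in all homogeneous three-spheres, as well as its version for all $H$ under a curvature bound (Theorem~\ref{thm:spheres}). The statements under a curvature bound extend to compact homogeneous manifolds of any dimension with a transitive semisimple group (Theorem~\ref{thm:semisimple}).

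Our second application concerns the critical mean curvature. In a closed quotient of $\mathbb{E}(M,\tau,\mu)$ with $2|H|>\Ch(M,\mu)$, every complete embedded $H$-surface with bounded curvature is compact or accumulates on a stable vertical cylinder (Theorem~\ref{thm:critical}). This extends the alternative between spheres and cigars in~\cite{DLM} to surfaces with no symmetry, and the cylinders cannot occur in the case of $\mathbb{E}(\kappa,\tau)$. We then treat non-compact spaces of subexponential growth. In $\mathrm{Nil}_3$ and $\widetilde{\mathrm{E}}(2)$, with any left-invariant metric and any $H\neq0$, there are no complete embedded stable $H$-surfaces, and complete embedded $H$-surfaces with bounded curvature are proper (Theorem~\ref{thm:Nil}).

The proofs rest on the distance $d$ from one sheet of the surface to the next one. It is classical that $d$ is almost a Jacobi function where it is small, see e.g.~\cite{CM,MR}. Our observation is that the gaps between the sheets have to fit in the ambient volume, so $d$ is \emph{integrable} however fast the area grows. This allows us to use $d$ as a cutoff function. Where there are no gaps, we use the ambient volume itself, in the spirit of Garnett's harmonic measures~\cite{Garnett} and of Oshikiri's work on Killing fields and minimal foliations~\cite{Oshikiri}. The way we use test functions of vanishing energy comes from criticality theory~\cite{PT}.

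We do not prove the two conjectures in full. We say nothing about stable surfaces that are merely immersed, about minimal surfaces in $\mathrm{Nil}_3$ or $\widetilde{\mathrm{E}}(2)$, or about simply connected spaces of exponential growth such as $\mathbb{H}^2\times\mathbb{R}$. For $H\neq0$, our properness results assume bounded curvature rather than positive injectivity radius.

Section~\ref{sec:preliminaries} introduces laminations, the gap function and the volume carried by the leaves. The dichotomy is proved in Section~\ref{sec:dichotomy} and applied to closed manifolds in Section~\ref{sec:closed}. Section~\ref{sec:growth} deals with spaces of subexponential growth.

\section{Preliminaries on $H$-laminations}\label{sec:preliminaries}

Let $X$ be a connected Riemannian manifold of dimension $n+1\geq3$ whose isometry group acts cocompactly. This covers closed and homogeneous manifolds, and implies that $X$ is complete with bounded geometry. An \emph{$H$-hypersurface} is a connected immersed hypersurface $\Sigma$ with a unit normal $N$ whose shape operator $A=-\overline\nabla N$ has constant trace $nH$. Its Jacobi operator and index form are
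\[L=\Delta+q,\qquad Q(\phi,\psi)=\int_\Sigma\bigl(\langle\nabla\phi,\nabla\psi\rangle-q\,\phi\psi\bigr),\qquad\text{where } q=|A|^2+\Ric(N,N).\]
We write $Q(\phi)=Q(\phi,\phi)$, and call $\Sigma$ \emph{stable} if $Q(\phi)\geq0$ for all compactly supported Lipschitz functions $\phi$. Solutions of $L\phi=0$ are \emph{Jacobi functions}. The \emph{angle function} $\nu=\langle\xi,N\rangle$ of a Killing field $\xi$ is one of them.

By \emph{embedded} we mean injectively immersed, not necessarily properly. One-sided minimal hypersurfaces are allowed: they are replaced by their two-sided covers, and stability refers to that cover. If $n=2$, every complete stable $H$-surface in $X$ has bounded second fundamental form~\cite{RST}.

\subsection{Laminations in the unit tangent bundle}
If $H\neq0$, limits of embedded hypersurfaces may have sheets that touch with opposite normals. To keep them apart we work in the unit tangent bundle $\mathsf p:UX\to X$.

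\begin{definition}
An \emph{$H$-lamination} of $X$ is a non-empty closed set $\LL\subset UX$ which is the disjoint union of the sets $N(\Lambda)$ for a family of complete $H$-hypersurfaces $\Lambda$, called \emph{leaves}, such that:
\begin{enumerate}[label=(\alph*)]
\item each map $N:\Lambda\to UX$ is injective;
\item the second fundamental forms of the leaves are uniformly bounded;
\item no leaf meets itself or another leaf transversally in $X$.
\end{enumerate}
We say that $\LL$ is \emph{stable} if all its leaves are stable.
\end{definition}

We identify $\Lambda$ with $N(\Lambda)$, so functions on $UX$ restrict to the leaves. The letter $C$ will denote positive constants depending only on the fixed data.

Given $v\in\LL$ with base point $x$, let $D_v$ be the intrinsic disk of a small fixed radius $r$ centered at $v$ in its leaf. We use Fermi coordinates $(y,s)\mapsto\exp_y(sN_y)$ around it. A \emph{plaque over $D_v$} is a small function $u$ on $D_v$ whose graph $s=u(y)$, oriented towards increasing $s$, is a piece of a leaf. The zero function is a plaque.

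\begin{lemma}\label{lem:local}
There are $r,\delta_0,C>0$ such that the following holds for all $v\in\LL$.
\begin{enumerate}[label=\emph{(\arabic*)}]
\item If $v'\in\LL$ is based at distance at most $\delta_0$ from $x=\mathsf p(v)$, then it makes an angle less than $\frac\pi8$ with $\partial_s$ or with $-\partial_s$. In the first case, $v'$ is the normal of a plaque over $D_v$.
\item Any two such plaques $u,u'$ satisfy $\|u-u'\|_{\mathcal C^3(D_v)}\leq C\inf_{D_v}|u-u'|$. In particular, they are totally ordered.
\item Any such plaque satisfies $|\nabla u|\leq C|u|$ and $|Lu|\leq Cu^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
By the curvature bound and elliptic regularity, each leaf contains around each of its points a graph of a fixed size with uniform bounds on the derivatives of every order. Two such graphs that pass very close to each other and are not almost tangent meet transversally. This gives (1), and the plaques extend to the disk of radius $2r$.

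All plaques solve the same quasilinear elliptic equation. Hence $u-u'$ solves a linear uniformly elliptic equation with uniformly controlled coefficients. Suppose that $u-u'$ vanishes somewhere but not identically. Take a ball where it has a strict sign and whose boundary touches the zero set. Hopf's lemma gives a zero with non-zero gradient, that is, a transverse intersection. Therefore $u-u'$ is identically zero or has no zeros, and (2) follows from the Harnack and Schauder estimates.

Finally, $L$ is the linearization of the mean curvature equation at $u=0$, so $|Lu|\leq C\|u\|^2_{\mathcal C^2(D_v)}$. Item (3) follows from (2) with $u'=0$.
\end{proof}

Let $\TT_v\subset[-\delta_0,\delta_0]$ be the closed set of those $t$ for which there is a plaque $u_t$ with $u_t(x)=t$. The normals of these plaques form a neighborhood of $v$ in $\LL$, which we call the \emph{box} at $v$.

We will use the theorem of Meeks, P\'erez and Ros~\cite{MPR10} that every limit leaf of a lamination of a Riemannian manifold by hypersurfaces with the same constant mean curvature is stable.

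\begin{lemma}\label{lem:closure}
Let $\Sigma$ be a complete embedded $H$-hypersurface with bounded second fundamental form. Then the closure $\LL$ of $N(\Sigma)$ is an $H$-lamination.
\begin{enumerate}[label=\emph{(\arabic*)}]
\item If $\Sigma$ is stable, then $\LL$ is stable.
\item If $\Sigma$ is not proper, then $\LL$ contains a stable $H$-lamination.
\end{enumerate}
\end{lemma}

\begin{proof}
Each $v\in\LL$ is the normal at the center of a disk of radius $r$ which is a smooth limit of disks of $\Sigma$. Two limit disks cannot meet transversally, since $\Sigma$ is embedded. By the above use of Hopf's lemma, two limit disks with a common normal vector agree near that vector. Hence these disks glue together into complete leaves.

Let $\LL'$ be the set of $v\in\LL$ such that $0$ is not isolated in $\TT_v$. By Lemma~\ref{lem:local}, it is a closed union of leaves. Given a leaf $\Lambda\subset\LL'$, pull back the metric of $X$ to $\Lambda\times(-\epsilon,\epsilon)$ by the normal exponential map. The plaques form a lamination of this manifold in the usual sense, and $\Lambda\times\{0\}$ is a limit leaf. Thus $\Lambda$ is stable by~\cite{MPR10}.

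Every leaf other than $N(\Sigma)$ lies in $\LL'$, which proves (1). If $\Sigma$ is not proper, there is a divergent sequence in $\Sigma$ whose normals converge to some $v$. This sequence meets infinitely many plaques over $D_v$. Hence $\LL'\neq\emptyset$, which proves (2).
\end{proof}

\subsection{The gap function}
Fix a sufficiently small $0<\delta\leq\frac12\delta_0$. The \emph{gap function} of an $H$-lamination $\LL$ is
\[d:\LL\to[0,\delta],\qquad d(v)=\inf\bigl(\{t\in\TT_v:t>0\}\cup\{\delta\}\bigr).\]

\begin{lemma}\label{lem:gap}
On each leaf $\Lambda$, either $d\equiv0$ or $d>0$. In the latter case:
\begin{enumerate}[label=\emph{(\arabic*)}]
\item $d$ is Lipschitz and $|\nabla d|\leq Cd$;
\item $d$ is smooth on $\{d<\delta\}$, where it satisfies $|Ld|\leq Cd^2$;
\item for every Borel set $B\subset X$ with $\delta$-neighborhood $B^\delta$,
\begin{equation}\label{eqn:packing}
\int_{\Lambda\cap\,\mathsf p^{-1}(B)}d\ \leq\ 4\vol(B^\delta).
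\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
Let $v\in\Lambda$. By Lemma~\ref{lem:local}(1), on the disk of radius $\frac12\delta_0$ centered at $v$, the function $d$ is the infimum of $\delta$ and the positive plaques over $D_v$. Since these plaques are totally ordered and $\LL$ is closed, on that disk we have $d=\delta$ or $d=\min\{u,\delta\}$ for a single plaque $u\geq0$. Hence $\{d=0\}$ is open and closed in $\Lambda$, and items (1) and (2) follow from Lemma~\ref{lem:local}(3).

As for (3), consider $F(v,t)=\exp(tv)$ on the set of pairs with $v\in\Lambda$ and $0<t<d(v)$. Its Jacobian is at least $\frac12$ if $\delta$ is small, so it suffices to show that $F$ is at most two-to-one.

Among any three preimages of a point there are two, say $(v,t)$ and $(v',t')$, such that $v'$ is the normal of a plaque $u$ over $D_v$, by Lemma~\ref{lem:local}(1). Suppose $u>0$. The point $F(v',t')=F(v,t)$ lies above the graph of $u$, so $0<u(x)<t<d(v)$, where $x=\mathsf p(v)$. This contradicts the definition of $d$. The case $u<0$ is ruled out by exchanging $v$ and $v'$. Hence $u=0$, and $(v,t)=(v',t')$ by uniqueness of Fermi coordinates.
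\end{proof}

\subsection{The volume carried by the leaves}
The projection $\mathsf p:\LL\to X$ is injective on each box, and its fibers have at most two points. Let $m$ be the measure on $\LL$ that agrees on each box with the pullback of the volume of $X$. It may vanish, and it is finite if $X$ is closed.

\begin{lemma}\label{lem:volume}
On the box at $v$ we have $\df m=w_t\,\df A_t\,\df t$ with $t\in\TT_v$. Here $\df A_t$ is the area element of the graph of $u_t$ and, for almost every $t\in\TT_v$, $w_t$ is a Jacobi function on this graph with $w_t\geq C^{-1}$. Consequently,
\begin{equation}\label{eqn:harmonic}
\int_{\LL}L\psi\,\df m=0\qquad\text{for all }\psi\in\mathcal C^\infty_0(UX).
\end{equation}
\end{lemma}

\begin{proof}
Extend $t\mapsto u_t$ affinely across the complementary intervals of $\TT_v$. By Lemma~\ref{lem:local}(2), this is a Lipschitz curve in $\mathcal C^3(D_v)$, and $t\mapsto u_t(y)$ is increasing and uniformly bi-Lipschitz for each $y$.

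For almost every $t$, the derivative $\dot u_t(y)$ exists for all $y$ in a fixed countable dense set. The difference quotients are bounded in $\mathcal C^3$, so they converge locally in $\mathcal C^2$. Almost every $t\in\TT_v$ is non-isolated in $\TT_v$, and then $\dot u_t$ is a limit of difference quotients of $H$-graphs. Thus $w_t=\dot u_t\langle\partial_s,N\rangle$ is a Jacobi function, and $w_t\geq C^{-1}$. The change of variables $s=u_t(y)$ along each normal geodesic gives $\df m=w_t\,\df A_t\,\df t$.

To prove~\eqref{eqn:harmonic}, we may use a partition of unity and assume that $\psi|_\LL$ is supported in the interior of a box. Then $\int w_tL\psi\,\df A_t=\int\psi Lw_t\,\df A_t=0$ for almost every $t\in\TT_v$.
\end{proof}

\section{The Killing dichotomy}\label{sec:dichotomy}

On a compact stable hypersurface, every non-negative subsolution of $L$ is a solution. We will show that the leaves of a stable lamination of a closed manifold have the same property, provided the subsolution depends only on the normal vector. We write $f_+=\max\{f,0\}$.

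\begin{proposition}\label{prop:subsolution}
Let $\LL$ be a stable $H$-lamination of a closed manifold $X$. Let $f\in\mathcal C^\infty(UX)$ satisfy $Lf\geq0$ at every point of $\LL$ where $f>0$. Then $f_+$ is a Jacobi function on every leaf.
\end{proposition}

\begin{proof}
Choose smooth convex functions $g_\epsilon:\mathbb R\to\mathbb R$ such that $g_\epsilon=0$ on $(-\infty,0]$ and $g_\epsilon'=1$ on $[\epsilon,+\infty)$. Then $|g_\epsilon(s)-s_+|\leq\epsilon$ and $|g_\epsilon(s)-sg'_\epsilon(s)|\leq\epsilon$, so
\begin{equation}\label{eqn:kato}
L\bigl(g_\epsilon(f)\bigr)=g_\epsilon'(f)Lf+g_\epsilon''(f)|\nabla f|^2+q\bigl(g_\epsilon(f)-fg_\epsilon'(f)\bigr)\geq-C\epsilon.
\end{equation}
Letting $\epsilon\to0$, we get $Q(f_+,\zeta)\leq0$ for every compactly supported Lipschitz function $\zeta\geq0$ on a leaf. By elliptic regularity, it is enough to show that $f_+$ is a weak solution. We will do so in three steps.

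\smallskip
\noindent\textbf{Step 1.} \emph{The claim holds on every leaf $\Lambda$ on which $d>0$.}

By~\eqref{eqn:packing} we have $d\in L^1(\Lambda)$. Let $K$ be an upper bound for $|f|$. Given $T>K/\delta$, define
\[\phi=\min\{f_+,Td\},\qquad\eta=f_+-\phi=(f-Td)_+.\]
The support of $\eta$ lies in $\{d\leq K/T\}$, where $d$ is smooth. Let $B_R$ be the intrinsic ball of radius $R$ about a fixed point of $\Lambda$. Take a compactly supported $1$-Lipschitz function $\chi:\Lambda\to[0,1]$ equal to $1$ on $B_R$. Then
\begin{equation}\label{eqn:split}
Q(\chi\phi)=Q(\phi,\chi^2f_+)-Q(\phi,\chi^2\eta)+\int_\Lambda\phi^2|\nabla\chi|^2.
\end{equation}
We will estimate the three terms separately.

For the first one, we have the identity
\[Q(\phi,\chi^2f_+)=Q(f_+,\chi^2\phi)+\int_\Lambda\langle f_+\nabla\phi-\phi\nabla f_+,\nabla\chi^2\rangle,\]
in which $Q(f_+,\chi^2\phi)\leq0$. The field $f_+\nabla\phi-\phi\nabla f_+$ vanishes almost everywhere on $\{\eta=0\}$, and equals $T(f\nabla d-d\,\nabla f)$ on $\{\eta>0\}$. By Lemma~\ref{lem:gap}(1), its length is at most $CTd$. Hence the first term is at most $CT\int_{\Lambda\setminus B_R}d$. So is the third one, because $\phi^2\leq KTd$.

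For the second term, note that $\phi=Td\leq K$ and $\eta\leq K$ on $\{\eta>0\}$. Lemma~\ref{lem:gap}(2) gives
\[-Q(\phi,\chi^2\eta)=T\int_\Lambda\chi^2\eta\,Ld\leq CT\int_\Lambda\eta\,d^2\leq CK^2\int_{\{d\leq K/T\}}d.\]
Plugging these estimates into~\eqref{eqn:split}, we obtain
\[Q(\chi\phi)\leq CK^2\int_{\{d\leq K/T\}}d+CT\int_{\Lambda\setminus B_R}d.\]
Since $d$ is positive and integrable, the first summand tends to zero as $T\to\infty$. We can choose $R=R(T)\to\infty$ so that the second one does too.

Thus the functions $\phi_T=\chi\phi$ satisfy $Q(\phi_T)\to0$. Moreover, $\phi_T=f_+$ on any given compact set if $T$ is large. Since $\Lambda$ is stable, $Q$ satisfies the Cauchy--Schwarz inequality. For every $\zeta\in\mathcal C_0^\infty(\Lambda)$ and large $T$, it gives
\[Q(f_+,\zeta)^2=Q(\phi_T,\zeta)^2\leq Q(\phi_T)\,Q(\zeta)\longrightarrow0.\]

\noindent\textbf{Step 2.} \emph{The claim holds on almost every plaque.}

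Fix $v\in\LL$ and $\zeta\in\mathcal C^\infty_0(D_v)$. Regard $\zeta$ as a function on each plaque over $D_v$, and consider the continuous function
\[\beta:\TT_v\to\mathbb R,\qquad\beta(t)=\int f_+\,L\zeta\,\df A_t.\]
The function $L(g_\epsilon(f))$ has zero $m$-integral by~\eqref{eqn:harmonic}, and it is bounded below by $-C\epsilon$ by~\eqref{eqn:kato}. Hence $\int_\LL|L(g_\epsilon(f))|\,\df m\leq2C\epsilon\,m(\LL)$. Using Lemma~\ref{lem:volume}, we find that
\[\int_{\TT_v}|\beta(t)|\,\df t=\lim_{\epsilon\to0}\int_{\TT_v}\left|\int\zeta\,L\bigl(g_\epsilon(f)\bigr)\,\df A_t\right|\df t=0.\]
Therefore $\beta=0$ almost everywhere on $\TT_v$.

\smallskip
\noindent\textbf{Step 3.} \emph{The claim holds everywhere.}

It remains to check that $\beta(0)=0$. If $\TT_v$ contains an interval $[0,\epsilon]$, this follows from Step~2 by continuity. Otherwise there are $t_j\in\TT_v$ with $t_j\geq0$ and $t_j\to0$ (possibly all zero), each of which is the lower endpoint of a complementary interval of $\TT_v$. Then $d>0$ on the leaf containing the graph of $u_{t_j}$. Step~1 yields $\beta(t_j)=0$, and again $\beta(0)=0$.
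\end{proof}

\begin{theorem}[Killing dichotomy]\label{thm:dichotomy}
Let $\xi$ be a Killing vector field on a closed Riemannian manifold $X$ of dimension $n+1$. Let $\Sigma$ be either
\begin{enumerate}[label=\emph{(\alph*)}]
\item a leaf of a stable $H$-lamination, or
\item a complete embedded stable $H$-hypersurface, assumed to have bounded second fundamental form if $n\geq3$.
\end{enumerate}
Then $\xi$ is everywhere tangent or everywhere transverse to $\Sigma$.
\end{theorem}

\begin{proof}
Case (b) reduces to (a) by~\cite{RST} and Lemma~\ref{lem:closure}(1). In case (a), apply Proposition~\ref{prop:subsolution} to $f(v)=\langle\xi,v\rangle$ and to $-f$. The functions $\nu_+$ and $(-\nu)_+$ are non-negative Jacobi functions on $\Sigma$. By the strong maximum principle, each of them is positive or identically zero.
\end{proof}

\begin{example}\label{ex:sharp}
Both alternatives occur for non-compact surfaces. An irrational plane in a flat torus is transverse to some Killing fields. If $M$ is a closed hyperbolic surface, the cylinder in $M\times\mathbb S^1$ over a simple non-closed complete geodesic is stable and tangent to the vertical field.

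Neither embeddedness nor the compactness of $X$ can be dropped. Let $\rho$ be the signed distance to a geodesic $\gamma\subset\mathbb H^2$. For each $c>1$, there is a complete embedded minimal surface in $\mathbb H^2\times\mathbb R$, invariant under the translations along $\gamma$, whose profile curve makes an angle $\theta$ with the horizontal given by $\cosh\rho\,\sin\theta=c$, see~\cite{ST}. Its vertical angle function $\cos\theta$ changes sign. The horizontal part of its normal is a nowhere vanishing multiple of $\nabla\rho$. Hence the surface is transverse to the translations along a geodesic orthogonal to $\gamma$, and so it is stable. Its projection to $M\times\mathbb S^1$ is a complete stable immersed surface for which the dichotomy fails.
\end{example}

\section{Complete embedded surfaces in closed manifolds}\label{sec:closed}

A hypersurface can be tangent to many Killing fields only if they form a subalgebra. This is the source of our first application.

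\begin{theorem}\label{thm:semisimple}
Let $X$ be a Riemannian manifold on which a compact semisimple Lie group acts transitively by isometries, and let $H\in\mathbb R$. Then $X$ has no stable $H$-lamination. In particular, every complete embedded $H$-hypersurface with bounded second fundamental form is compact and unstable.
\end{theorem}

\begin{proof}
Let $\mathfrak g$ be the Lie algebra of the group, viewed as an algebra of Killing fields. Suppose that $\Lambda$ is a leaf of a stable $H$-lamination. By transitivity, the fields in $\mathfrak g$ tangent to $\Lambda$ at a given point form a hyperplane $\mathfrak h$. By Theorem~\ref{thm:dichotomy} they are tangent to $\Lambda$ everywhere, so $\mathfrak h$ is a subalgebra.

Take an invariant inner product on $\mathfrak g$. Then $\mathfrak h$ acts on the line $\mathfrak h^\perp$ by skew-symmetric maps, hence trivially. Thus $\mathfrak h^\perp$ is central, which is impossible in a semisimple algebra. The last assertion follows from Lemma~\ref{lem:closure}.
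\end{proof}

\begin{theorem}\label{thm:spheres}
Let $X$ be the three-sphere with any homogeneous Riemannian metric, and let $H\in\mathbb R$.
\begin{enumerate}[label=\emph{(\alph*)}]
\item There are no complete embedded stable $H$-surfaces in $X$.
\item Every complete embedded $H$-surface in $X$ with bounded second fundamental form is compact.
\item Every complete embedded minimal surface in $X$ with finite topology, or more generally with positive injectivity radius, is compact.
\end{enumerate}
\end{theorem}

\begin{proof}
The manifold $X$ is isometric to $\mathrm{SU}(2)$ with a left-invariant metric, see~\cite{MP12}. Items (a) and (b) follow from Theorem~\ref{thm:semisimple} and~\cite{RST}.

For item (c) we need two known results. A complete embedded minimal surface of finite topology in a homogeneous three-manifold has positive injectivity radius~\cite{MP17}. The closure of a complete embedded minimal surface with positive injectivity radius in a Riemannian three-manifold is a minimal lamination~\cite{MR}, so its second fundamental form is bounded on compact subsets of the ambient space. Since $X$ is compact, item (b) applies.
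\end{proof}

\begin{remark}
We can also take $f\equiv1$ in Proposition~\ref{prop:subsolution}, since $q\geq nH^2+\Ric(N,N)$. Hence a closed manifold of any dimension with $\Ric>-nH^2$ has no stable $H$-lamination. By Lemma~\ref{lem:closure}, its complete embedded $H$-hypersurfaces with bounded second fundamental form are compact. This covers all $H$ in positive Ricci curvature, and $|H|>1$ in closed hyperbolic manifolds.
\end{remark}

We now turn to Killing submersions. Let $M$ be a non-compact simply connected Riemannian surface and let $\tau,\mu\in\mathcal C^\infty(M)$ with $\mu>0$. As in~\cite{LerMan,DLM}, we denote by $\pi:\mathbb E(M,\tau,\mu)\to M$ the Killing submersion with bundle curvature $\tau$ whose vertical Killing field $\xi$ has length $\mu$. By~\cite[Thm.~5.1]{DLM}, it has no entire $H$-graph if
\begin{equation}\label{eqn:supercritical}
2|H|>\Ch(M,\mu)=\inf_D\frac{\int_{\partial D}\mu}{\int_D\mu},
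\end{equation}
where $D$ ranges over the relatively compact open subsets of $M$ with piecewise smooth boundary. Surfaces tangent to $\xi$ are called \emph{vertical cylinders}.

\begin{theorem}\label{thm:critical}
Let $X$ be a closed quotient of $\mathbb E(M,\tau,\mu)$ by a group of isometries that acts freely and properly and preserves $\xi$. Assume that $H$ satisfies~\eqref{eqn:supercritical}. Let $\Sigma\subset X$ be a complete embedded $H$-surface which is either stable, or non-compact with bounded second fundamental form. Then the closure of $\Sigma$ contains a complete stable vertical $H$-cylinder.

In particular, if $X$ is such a quotient of $\mathbb E(\kappa,\tau)$ with $\kappa\leq0$ and $4H^2+\kappa>0$, then $X$ has no complete embedded stable $H$-surfaces, and every complete embedded $H$-surface with bounded second fundamental form is compact.
\end{theorem}

\begin{proof}
By~\cite{RST} and Lemma~\ref{lem:closure}, the closure of $N(\Sigma)$ contains a stable $H$-lamination $\LL$. If $\nu$ vanishes at some point of $\LL$, then the leaf through that point is vertical by Theorem~\ref{thm:dichotomy}, and we are done.

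Otherwise, $|\nu|/\mu\geq c>0$ on $\LL$ by compactness. Let $\widetilde\Lambda$ be a lift of a leaf to $\mathbb E(M,\tau,\mu)$. Then $\|\df\pi(w)\|\geq c\|w\|$ for every vector $w$ tangent to $\widetilde\Lambda$. Since $\widetilde\Lambda$ is complete, $\pi:\widetilde\Lambda\to M$ is a covering map. Thus $\widetilde\Lambda$ is an entire $H$-graph, in contradiction with~\eqref{eqn:supercritical}.

In the case of $\mathbb E(\kappa,\tau)$ we have $\Ch(\mathbb M^2(\kappa),1)=\sqrt{-\kappa}$. A complete vertical $H$-cylinder is flat and has $L=\Delta+4H^2+\kappa$, so it is unstable if $4H^2+\kappa>0$.
\end{proof}

\section{Non-existence and properness in spaces of subexponential growth}\label{sec:growth}

Assume now that $X$ has subexponential volume growth. Then $\Ch(X)=0$, and in the homogeneous case the critical mean curvature is zero. The gap function need not be integrable any more, but it is integrable against every exponential weight. This turns out to be enough when $H\neq0$.

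\begin{theorem}\label{thm:growth}
Let $X$ be simply connected with subexponential volume growth. Let $\xi_1,\dots,\xi_k$ be Killing fields invariant under a group $G$ of isometries that acts cocompactly. If $X$ has a stable $H$-lamination with $H\neq0$, then there is a complete stable $H$-hypersurface immersed in $X$ that is tangent to all the fields $\xi_1,\dots,\xi_k$.
\end{theorem}

\begin{proof}
Since $X$ has bounded geometry, there is a smooth function $\varrho$ with bounded gradient and Hessian that differs by a bounded amount from the distance to a point. For $0<a\leq1$, the weight $\chi_a=e^{-a\varrho}$ satisfies
\begin{equation}\label{eqn:weight}
\int_X\chi_a<+\infty,\qquad|\overline\nabla\chi_a|+|\overline\nabla{}^2\chi_a|\leq Ca\chi_a.
\end{equation}
We first record a version of the argument of Heinz used in~\cite{DLM}:
\begin{equation}\label{eqn:heinz}
\text{no locally Lipschitz unit vector field $Y$ on $X$ satisfies $\diver Y=-nH$.}
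\end{equation}
Indeed, such a field would give $n|H|\int_X\chi_a\leq Ca\int_X\chi_a$ for all small $a$.

\smallskip
\noindent\textbf{Step 1.} \emph{We may assume that $d>0$ on some leaf.}

Suppose that every set $\TT_v$ is the whole interval $[-\delta_0,\delta_0]$. Then $\mathsf p:\LL\to X$ is a proper local homeomorphism, hence a covering map. Since $X$ is simply connected, it has a section $Y$, which is locally Lipschitz by Lemma~\ref{lem:local}(2). This unit field is normal to a foliation by $H$-hypersurfaces, so $\diver Y=-nH$, against~\eqref{eqn:heinz}.

Therefore some plaque is isolated from one side. After reversing all the normals if necessary, we get a stable leaf $\Lambda$ on which $d>0$. Note that $\Lambda$ has bounded geometry.

\smallskip
\noindent\textbf{Step 2.} \emph{For each $0<\epsilon\leq1$, there is a smooth function $u$ on $\Lambda$ such that $0<u\leq d$ and $Lu\leq\epsilon u$.}

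Fix a non-zero function $\rho\in\mathcal C_0^\infty(\Lambda)$ with $\rho\geq0$. Since $\Lambda$ is stable and $q$ is bounded, the form $Q(\phi)+\epsilon\int\phi^2$ is coercive on $H^1(\Lambda)$. Hence there is $u\in H^1(\Lambda)$ with $\epsilon u-Lu=\rho$. This function is smooth and positive, and it is bounded by local elliptic estimates.

Let $C$ be the constant in Lemma~\ref{lem:gap}(2). After multiplying $u$ and $\rho$ by a small constant, we may assume that $\sup u<\min\{\delta,\epsilon/C\}$ and that $u\leq d$ on the support of $\rho$. The function $\eta=(u-d)_+$ lies in $H^1(\Lambda)$, because $|\nabla d|\leq Cd\leq Cu$ on $\{\eta>0\}$. On this set we have $Lu=\epsilon u$ and $Ld\leq Cd^2\leq\epsilon d$, so $(\epsilon-L)(u-d)\leq0$. Testing with $\eta$ gives $Q(\eta)+\epsilon\int\eta^2\leq0$. Thus $\eta=0$, that is, $u\leq d$.

By~\eqref{eqn:packing} and~\eqref{eqn:weight}, we also get
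\begin{equation}\label{eqn:finite}
\int_\Lambda\chi_au<+\infty\qquad\text{for all }0<a\leq1.
\end{equation}

\noindent\textbf{Step 3.} \emph{There is a complete stable $H$-hypersurface on which none of the functions $\nu_i=\langle\xi_i,N\rangle$ changes sign.}

The functions $\nu_i$ and their gradients are bounded on $\Lambda$. By the computation in~\eqref{eqn:kato}, the distribution $\sigma=\sum_iL\bigl((\nu_i)_+\bigr)$ is a non-negative Radon measure on $\Lambda$. Let $u$ be as in Step~2 and let $\theta\in\mathcal C_0^\infty(\Lambda)$ be non-negative. Expanding $L(\theta u)$ and integrating the term $\langle\nabla\theta,\nabla u\rangle$ by parts, we obtain
\[\int_\Lambda\theta u\,\df\sigma=\sum_i\int_\Lambda(\nu_i)_+L(\theta u)\leq C\int_\Lambda\bigl(\epsilon\theta+|\nabla\theta|+|\Delta\theta|\bigr)u.\]
Take $\theta=\chi_a\theta_R$, where the $\theta_R$ are intrinsic cutoff functions equal to $1$ on $B_R$, with uniformly bounded first and second derivatives. By~\eqref{eqn:finite}, the terms with derivatives of $\theta_R$ tend to zero as $R\to\infty$. Hence
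\begin{equation}\label{eqn:upper}
\int_\Lambda\chi_au\,\df\sigma\leq C_1(\epsilon+a)\int_\Lambda\chi_au,
\end{equation}
where $C_1$ does not depend on $\epsilon$ or $a$.

Suppose that there are $R_0,c_0>0$ such that $\sigma(B)\geq c_0$ for every intrinsic ball $B\subset\Lambda$ of radius $R_0$. The function $u$ is a positive supersolution of $\Delta+q-\epsilon$. The weak Harnack inequality~\cite[Thm.~8.18]{GT}, applied along chains of small balls, gives
\[\int_B\chi_au\leq C\inf_B(\chi_au)\leq\frac C{c_0}\int_B\chi_au\,\df\sigma,\]
with $C$ independent of $B$, $\epsilon$ and $a$. Summing over a cover of $\Lambda$ by such balls with bounded overlap, we get $\int_\Lambda\chi_au\leq C_2\int_\Lambda\chi_au\,\df\sigma$. This contradicts~\eqref{eqn:finite} and~\eqref{eqn:upper} if $\epsilon+a<(C_1C_2)^{-1}$.

Therefore there are points $x_j\in\Lambda$ such that $\sigma(B_j(x_j))\leq1/j$. Use $G$ to move them into a fixed compact set. A subsequence of the resulting pointed immersions converges smoothly to a complete stable $H$-hypersurface $\Sigma$. Since $G$ preserves the fields $\xi_i$, each $(\nu_i)_+$ is a Jacobi function on $\Sigma$. Thus $\nu_i>0$ everywhere or $\nu_i\leq0$ everywhere.

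\smallskip
\noindent\textbf{Step 4.} \emph{We can arrange that $\nu_i\equiv0$ for all $i$.}

Suppose that $\inf_\Sigma|\nu_1|>0$. The flow of $\xi_1$ defines a local diffeomorphism $\Sigma\times\mathbb R\to X$. Since $\xi_1$ is bounded and $|\nu_1|$ is bounded away from zero, the pullback metric dominates a multiple of the product metric, so it is complete. The map is then a covering, hence a diffeomorphism. The unit normals of the translates of $\Sigma$ contradict~\eqref{eqn:heinz}.

Hence $\nu_1\to0$ along a sequence of points of $\Sigma$. Take a new limit based at these points, as in Step~3. On this limit, $\nu_1$ does not change sign and has a zero, so $\nu_1\equiv0$ by the strong maximum principle. The other functions $\nu_i$ still do not change sign. We finish by repeating the argument for $\nu_2,\dots,\nu_k$.
\end{proof}

The non-compact simply connected homogeneous three-manifolds of subexponential growth are $\mathbb R^3$, $\mathbb S^2\times\mathbb R$, and the groups $\mathrm{Nil}_3$ and $\widetilde{\mathrm E}(2)$ with left-invariant metrics, see~\cite{MP12}. In the first two, the next result follows from~\cite{Rosenberg}. In the other two, the estimate in~\cite{Rosenberg} only applies if $|H|$ is large enough.

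\begin{theorem}\label{thm:Nil}
Let $X$ be $\mathrm{Nil}_3$ or $\widetilde{\mathrm E}(2)$ with any left-invariant metric, and let $H\neq0$.
\begin{enumerate}[label=\emph{(\alph*)}]
\item There are no complete embedded stable $H$-surfaces in $X$.
\item Every complete embedded $H$-surface in $X$ with bounded second fundamental form is proper.
\end{enumerate}
\end{theorem}

\begin{proof}
By~\cite{RST} and Lemma~\ref{lem:closure}, it suffices to show that $X$ has no stable $H$-lamination. Suppose that there is one. Both groups have polynomial volume growth, so Theorem~\ref{thm:growth} applies.

In the case of $\mathrm{Nil}_3=\mathbb E(0,\tau)$, the vertical Killing field is invariant under all left translations. We get a complete stable vertical $H$-cylinder. This is impossible, since such a cylinder is flat and has $L=\Delta+4H^2$.

In the case of $\widetilde{\mathrm E}(2)$, write $X=\mathbb R^2\rtimes_B\mathbb R$ with coordinates $(x,y,z)$, where $B$ is a traceless matrix such that $e^{z_0B}$ is the identity for some $z_0>0$. The planes $z=\text{const}$ have mean curvature $\frac12\operatorname{tr}B=0$, see~\cite{MP12}. The Killing fields $\partial_x$ and $\partial_y$ are invariant under the cocompact subgroup $\mathbb R^2\times z_0\mathbb Z$. We get an $H$-surface tangent to both fields. It must lie in one of these minimal planes, which contradicts $H\neq0$.
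\end{proof}

\begin{remark}
Some restriction on $H$ is needed for properness in a general homogeneous three-manifold. Coskunuzer, Meeks and Tinaglia~\cite{CMT} constructed complete embedded non-proper $H$-planes in $\mathbb H^2\times\mathbb R$ for every $0<H<\frac12$, that is, below the critical mean curvature. Above it, our method does not reach $\mathbb H^2\times\mathbb R$ itself, because~\eqref{eqn:packing} only gives~\eqref{eqn:finite} when $a$ exceeds the exponential growth rate of the ambient volume.
\end{remark}

\end{document}
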